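\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\Cap{\mathtt{Cap}}
\def\P{\mathbb P}
\def\E{\mathbb E}
\def\Sp{\mathscr S}
\def\Pv{\mathscr P}
\def\diam{\mathrm{diam}}
\def\dist{\mathrm{dist}}

\title{Fourier spectrum of critical percolation and capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the spectral sample of a crossing event in critical percolation on the triangular lattice hits any set in the bulk with probability comparable to its $5/4$-capacity. The same holds for the pivotal set, so both are intersection-equivalent to fractal percolation. This determines exactly which deterministic sets of sites can be resampled without affecting the crossing, and which ones decorrelate it. The proof rests on a criterion for sharpness of the second moment method that needs no Markov property.
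\end{abstract}

\section{Introduction}
For many random fractals, the chance of hitting a given set is measured by a capacity. For $\beta>0$ and a finite set $A\subset\mathbb R^d$, put
\begin{equation}\label{eq:cap}
\Cap_\beta(A):=\Big(\inf_\mu\sum_{x,y\in A}\frac{\mu(x)\mu(y)}{(|x-y|\vee1)^{\beta}}\Big)^{-1},
\end{equation}
with $\mu$ ranging over probability measures on $A$. The model case is fractal percolation in a cube of $\mathbb Z^d$ of side $2^k$, with retention probability $2^{-\beta}$. By Lyons \cite{L} and Peres \cite{P}, it hits a subset $A$ of the cube with probability comparable to $2^{-\beta k}\Cap_\beta(A)$. Bai, Chen and Peres \cite{BCP} obtained such an estimate for Minkowski sums of fractal percolations, and Schapira \cite{S} recently obtained one for critical percolation clusters in high dimensions.

Here we consider the random set that governs noise sensitivity of planar percolation. Let $\omega$ be critical site percolation on the triangular lattice $\mathbb T=\mathbb Z+e^{i\pi/3}\mathbb Z$, with $\omega_x=1$ for open sites and $\omega_x=-1$ for closed ones. Let $f_n(\omega)=1$ if the square $[0,n]^2$ has an open left-right crossing, and $f_n(\omega)=-1$ otherwise, that is, if it has a closed top-bottom crossing. The \emph{pivotal set} $\Pv_n$ consists of the sites whose flip changes $f_n$. The \emph{spectral sample} $\Sp_n$ is the random set of sites with law
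\[
\P(\Sp_n=S)=\widehat f_n(S)^2,\qquad \widehat f_n(S):=\E\Big[f_n(\omega)\prod_{x\in S}\omega_x\Big].
\]
Let $\omega^A$ agree with $\omega$ outside $A$ and with an independent copy $\omega'$ on $A$. Expanding in the Fourier basis gives
\begin{align}
2\,\P\big(f_n(\omega)\ne f_n(\omega^A)\big)&=\P(\Sp_n\cap A\ne\emptyset),\label{eq:flip}\\
\mathrm{Cov}\big(f_n(\omega),f_n(\omega^A)\big)&=\P(\Sp_n\ne\emptyset,\ \Sp_n\cap A=\emptyset).\label{eq:cov}
\end{align}

The question of how the crossing reacts to noise on a prescribed set of bits goes back to Benjamini, Kalai and Schramm \cite{BKS}. Garban, Pete and Schramm \cite{GPS} answered it for sufficiently dense sets, guided by an analogy between $\Sp_n$ and fractal percolation. We show that for hitting probabilities this analogy is exact up to constants, and we answer the question for all sets. Throughout, $a\lesssim b$ means $a\le Cb$, and $a\asymp b$ means $a\lesssim b\lesssim a$.

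\begin{theorem}\label{thm:main}
Let $U\subset(0,1)^2$ be compact. For every large $n$ and every set of sites $A\subset nU$,
\[
\P(\Sp_n\cap A\ne\emptyset)\asymp\P(\Pv_n\cap A\ne\emptyset)\asymp n^{-5/4}\Cap_{5/4}(A).
\]
The constants depend only on $U$.
\end{theorem}

\begin{remark}
In the language of \cite{P}, both $\Sp_n$ and $\Pv_n$ are intersection-equivalent in the bulk to planar fractal percolation with retention probability $2^{-5/4}$. By \eqref{eq:flip}, resampling all of $A$ changes the crossing about as often as $A$ contains a single pivotal site.
\end{remark}

\begin{remark}
The lower bounds follow from known two-point estimates, and the new part is the upper bounds. To our knowledge, the only upper bounds available for general $A$ came from covering it by boxes, which gives a Hausdorff content in place of the capacity. For example, if $A$ discretizes a $5/4$-regular Cantor set of diameter of order $n$, covering gives the trivial bound $O(1)$, whereas the true order is $1/\log n$.
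\end{remark}

Our proof resembles in outline that of the upper bound in \cite{BCP}. One extracts from the hitting event a measure on $A$ whose energy on a tree is at most a constant over the hitting probability, and then passes to Euclidean energy by counting neighbouring cubes. In \cite{BCP} the measure comes from the method of Fitzsimmons and Salisbury \cite{FS} for Markov chains. No Markov description of $\Sp_n$ is known. The next theorem shows that a correlation inequality for two distant sets is enough. Write $\Cap_\pi$ for \eqref{eq:cap} with $\pi(|x-y|\vee1)$ in the denominator.

\begin{theorem}\label{thm:key}
Let $d,M\ge1$, and let $\pi:[1,\infty)\to(0,\infty)$ satisfy
\begin{equation}\label{eq:pi}
M^{-1}(R/r)^{1/M}\le\pi(R)/\pi(r)\le M(R/r)^M,\qquad 1\le r\le R.
\end{equation}
Let $X$ be a random subset of a finite set $D\subset\mathbb Z^d$, and write
\[
h(A):=\P(X\cap A\neq\emptyset),\qquad h(A,B):=\P(X\cap A\neq\emptyset,\ X\cap B\neq\emptyset).
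\]
Suppose that $h(\{x\})\le M\pi(1)$ for all $x\in D$, and that
\begin{equation}\label{eq:two}
h(A,B)\ge\frac{h(A)h(B)}{M\pi(\dist(A,B))}
\end{equation}
for all nonempty $A,B\subset D$ with $\dist(A,B)\ge M(1+\diam(A)+\diam(B))$. Then $h(A)\lesssim\Cap_\pi(A)$ for every $A\subset D$, with a constant depending only on $d,M$.
\end{theorem}

The first consequence of Theorem \ref{thm:main} is the classification of deterministic noise.

\begin{corollary}\label{cor:noise}
Let $A_n$ be any sets of sites.
\begin{enumerate}[label=(\alph*)]
\item $\P(f_n(\omega)\ne f_n(\omega^{A_n}))\to0$ if and only if $n^{-5/4}\Cap_{5/4}(A_n\cap nU)\to0$ for every compact $U\subset(0,1)^2$.
\item $\mathrm{Cov}(f_n(\omega),f_n(\omega^{A_n}))\to0$ if and only if, for every compact $U\subset(0,1)^2$, there is $c>0$ such that every axis-parallel square $J\subset U$, of any side $s>0$, satisfies
\begin{equation}\label{eq:dense}
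\liminf_{n\to\infty}\,(sn)^{-5/4}\Cap_{5/4}(A_n\cap nJ)\ge c.
\end{equation}
\end{enumerate}
\end{corollary}

The second concerns gluing. On the way to proving that the scaling limit of percolation is a black noise, Schramm and Smirnov \cite{SS} showed that a crossing can be predicted without looking near a given curve of finite length. We identify all compact sets with this property.

\begin{corollary}\label{cor:glue}
Let $K\subset[0,1]^2$ be compact, and let $\mathcal F_{n,s}$ be generated by the sites at distance more than $sn$ from $nK$. Then
\[
\lim_{s\to0}\limsup_{n\to\infty}\E\big[\mathrm{Var}(f_n\mid\mathcal F_{n,s})\big]=0
\]
if and only if $K$ has zero Riesz capacity of order $5/4$, that is, $\iint|x-y|^{-5/4}\,d\nu(x)\,d\nu(y)=\infty$ for every probability measure $\nu$ on $K$.
\end{corollary}

Theorem \ref{thm:key} also gives the planar counterpart of Schapira's estimate. Let $\alpha_1(r)$ be the probability of an open path from $0$ to distance $r$, which is $r^{-5/48+o(1)}$ by \cite{LSW}.

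\begin{corollary}\label{cor:cluster}
For every finite $A\subset\mathbb T$ containing $0$ and every site $x\ne0$ with $|x|\ge2\diam(A)$,
\[
\P(0\leftrightarrow x+A)\asymp\alpha_1(|x|)^2\,\Cap_{1/\alpha_1}(A),
\]
with absolute constants.
\end{corollary}

The spectral approach to percolation began in \cite{BKS}, and the size of $\Sp_n$ was determined in \cite{GPS}. The sets $\Sp_n$ and $\Pv_n$ have different laws but the same one- and two-point marginals, an observation credited to Kalai in \cite{GPS}. The sufficiency of \eqref{eq:dense} is a weighted version of the argument of \cite{GPS}, while its necessity needs our upper bound. Comparing a recursion on a tree with a capacity goes back to Lyons \cite{L}; see also Pemantle and Peres \cite{PP}. To verify \eqref{eq:two} we adapt Kesten's separation of arms \cite{K,N} from a point to an arbitrary set.

Section \ref{sec:main} proves Theorem \ref{thm:main} in the following steps.
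\begin{itemize}
\item In Section \ref{sec:tree} we prove Theorem \ref{thm:key} by building a flow on a tree of cubes.
\item Section \ref{sec:facts} lists the percolation estimates we use, and Section \ref{sec:lower} gives the lower bound.
\item In Section \ref{sec:sep} we show how to connect the arms that leave two distant boxes.
\item In Section \ref{sec:upper} we deduce \eqref{eq:two}, and hence the upper bound.
\end{itemize}
The three corollaries are proved in Sections \ref{sec:noise}--\ref{sec:cluster}, and Section \ref{sec:remark} says what is not covered.

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

\subsection{Flow on a tree}\label{sec:tree}

\begin{proof}[Proof of Theorem \ref{thm:key}]
Fix $A$ with $h(A)>0$, and an integer $b\ge2$ chosen below. After a translation, $D\subset[0,b^m)^d$ for some $m$. The cubes of level $k$ are the sets $b^k(z+[0,1)^d)\cap\mathbb Z^d$, $z\in\mathbb Z^d$, contained in $[0,b^m)^d$. They form a tree whose leaves are single sites.

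Call two children of a cube of level $k$ \emph{far} if their distance is at least $3M\sqrt d\,b^{k-1}$. A child fails to be far from at most $N$ children, itself included, where $N=N(d,M)$ does not depend on $b$. By \eqref{eq:pi} we can fix $b=b(d,M)$ so that
\begin{equation}\label{eq:b}
N\pi(b^{k-1})\le\tfrac12\pi(b^k),\qquad k\ge1.
\end{equation}

Put $h_Q:=h(A\cap Q)$, and discard the cubes with $h_Q=0$. Let $s_Q$ be the sum of $h_{Q'}$ over the children $Q'$ of $Q$. Define a probability measure $\mu$ on $A$ by giving mass $1$ to the root and setting
\[
\mu(Q'):=\mu(Q)\,h_{Q'}/s_Q
\]
for each child $Q'$ of $Q$. Let
\[
w_k:=\sum_{Q\text{ of level }k}\frac{\mu(Q)^2}{h_Q},\qquad
e_k:=\sum_{Q\text{ of level }k}\frac{\mu(Q)^2}{\pi(b^k)}.
\]
Then $w_m=1/h(A)$ and $e_0\le Mw_0$. Since $\sum_{Q'}\mu(Q')^2/h_{Q'}=\mu(Q)^2/s_Q$, we also have
\begin{equation}\label{eq:tele}
w_k-w_{k-1}=\sum_{Q\text{ of level }k}\mu(Q)^2\Big(\frac1{h_Q}-\frac1{s_Q}\Big)\ge0.
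\end{equation}

Let $Q$ have level $k\ge1$, and let $Z$ count its children that meet $X\cap A$. For far children $Q',Q''$, \eqref{eq:two} and \eqref{eq:pi} give
\[
s_Q-h_Q=\E[(Z-1)_+]\ge h(A\cap Q',A\cap Q'')\gtrsim\frac{h_{Q'}h_{Q''}}{\pi(b^k)}.
\]
As $1/h_Q-1/s_Q\ge(s_Q-h_Q)/s_Q^2$, it follows that
\begin{equation}\label{eq:far}
\frac{\mu(Q')\mu(Q'')}{\pi(b^k)}\lesssim\mu(Q)^2\Big(\frac1{h_Q}-\frac1{s_Q}\Big).
\end{equation}
For the remaining pairs we use $2xy\le x^2+y^2$, and obtain
\[
\mu(Q)^2\le N\sum_{Q'}\mu(Q')^2+\sum_{Q',Q''\text{ far}}\mu(Q')\mu(Q'').
\]
Divide by $\pi(b^k)$ and sum over $Q$. Each cube has at most $b^{2d}$ far pairs of children, so \eqref{eq:b}, \eqref{eq:tele} and \eqref{eq:far} yield
\[
e_k\le\tfrac12e_{k-1}+C(w_k-w_{k-1}).
\]
Summing over $k$ gives $\sum_{k=0}^me_k\lesssim w_m=1/h(A)$.

It remains to pass to Euclidean energy. For $x,y\in A$, let $k\ge0$ be minimal with $|x-y|_\infty\le b^k$. Then $k\le m$ and $|x-y|\vee1\asymp b^k$. Moreover, the cube of level $k$ containing $y$ is one of the at most $3^d$ cubes equal or adjacent to the one containing $x$. Using $2xy\le x^2+y^2$ again,
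\[
\sum_{x,y}\frac{\mu(x)\mu(y)}{\pi(|x-y|\vee1)}\lesssim\sum_{k=0}^me_k\lesssim\frac1{h(A)}.\qedhere
\]
\end{proof}

\subsection{Percolation estimates}\label{sec:facts}

We identify $a+be^{i\pi/3}\in\mathbb T$ with $(a,b)\in\mathbb Z^2$, and write $\|\cdot\|$ for the sup norm in these coordinates. Distances change by a bounded factor, which only affects $M$ in Theorem \ref{thm:key}. A \emph{box} is a set $\Lambda(z,r):=\{x:\|x-z\|\le r\}$. Its boundary $\partial\Lambda(z,r)$ consists of its sites with a neighbour outside it. Define the strip
\[
T_1(z,r):=z+(4r,8r]\times[-r,r],
\]
and let $T_2,T_3,T_4$ be its images under successive counterclockwise quarter turns of the coordinates about $z$. Colour $i$ means open for odd $i$ and closed for even $i$. A set $V$ is \emph{pivotal} if $f_n$ can be changed by changing sites of $V$. This event depends only on the sites outside $V$.

Besides the RSW theorem, the FKG inequality and Reimer's inequality \cite{R}, we use the following facts. Unless another source is given, see \cite{K,N}.

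\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} An annulus of radii $1\le r<R$ has a monochromatic crossing with probability $\lesssim(r/R)^{c_0}$, for some $c_0\in(0,1)$. Within a half-plane whose boundary passes through its centre, it has crossings of both colours with probability $\lesssim r/R$, and three alternating crossings with probability $\lesssim(r/R)^2$.
\item\label{F2} It has four alternating crossings with probability $\asymp(r/R)^{5/4}$. The exponent is due to Smirnov and Werner \cite{SW}. The estimate up to constants follows from Du, Gao, Li and Zhuang \cite{DGLZ} and quasi-multiplicativity.
\item\label{F3} (Arms with prescribed landing.) For compact $U\subset(0,1)^2$ there is $\varepsilon_U>0$ such that, for $z\in nU$ and $8\le L\le\varepsilon_Un$, the following event has probability $\gtrsim(L/n)^{5/4}$. For $i=1,2,3,4$, a path of colour $i$ joins the inner end of $T_i(z,L)$ to the right, top, left and bottom side of $[0,n]^2$ respectively, and meets $\Lambda(z,8L)$ only in $T_i(z,L)$.
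\item\label{F4} (Generalized FKG.) Let $V,V^+,V^-$ be disjoint finite sets of sites. Let $E^+,F^+$ be increasing events and $E^-,F^-$ decreasing events, where $E^\pm$ depends on $V\cup V^\pm$ and $F^\pm$ on $V^\pm$. Then
\[
\P(E^+\cap E^-\cap F^+\cap F^-)\ge\P(E^+\cap E^-)\P(F^+)\P(F^-).
\]
\end{enumerate}
Constants may depend on $U$. We often drop the index $n$ from $f_n,\Sp_n,\Pv_n$.

\subsection{Lower bound of Theorem \ref{thm:main}}\label{sec:lower}

Let $X$ be $\Sp$ or $\Pv$. These sets have the same one- and two-point marginals \cite[Section 2]{GPS}. For $x,y\in nU$ and $\rho=|x-y|\vee1$, \ref{F2} and \ref{F3} give
\[
\P(x\in X)\asymp n^{-5/4},\qquad
\P(x,y\in X)\lesssim\rho^{-5/2}(\rho/n)^{5/4}=n^{-5/4}\rho^{-5/4}.
\]
For a probability measure $\mu$ on $A$, we get
\[
\P(X\cap A\ne\emptyset)\ge\frac{\E[\mu(X)]^2}{\E[\mu(X)^2]}\gtrsim n^{-5/4}\Big(\sum_{x,y}\frac{\mu(x)\mu(y)}{(|x-y|\vee1)^{5/4}}\Big)^{-1}.
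\]
Optimizing over $\mu$ proves both lower bounds.

\subsection{Separation of arms}\label{sec:sep}

For an integer $r\ge8$, let $\mathcal A(z,r):=\Lambda(z,2r)\setminus\Lambda(z,r)$. A \emph{crossing cluster} is a monochromatic connected component of $\mathcal A(z,r)$ that meets $\partial\Lambda(z,2r)$ and is adjacent to $\Lambda(z,r)$. Crossing clusters are cyclically ordered, with alternating colours. A \emph{quadruple} consists of four distinct crossing clusters $K_1,\dots,K_4$ in counterclockwise order, not necessarily consecutive, with $K_i$ of colour $i$.

\begin{definition}
A configuration $\xi$ on $\mathcal A(z,r)$ is \emph{$\eta$-good} if for each of its quadruples there are disjoint sets $W_1,\dots,W_4$, with
\[
T_i(z,r)\subset W_i\subset T_i(z,r)\cup\mathcal A(z,2r),
\]
such that the following holds for each $i$. Given $\xi$, with probability at least $\eta$, a path of colour $i$ in $\mathcal A(z,r)\cup W_i$ joins $K_i$ to the outer end of $T_i(z,r)$.
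\end{definition}

Such a path crosses $T_i(z,r)$ lengthwise. Given $\xi$, its existence is a monotone event of the sites in $W_i$.

\begin{lemma}\label{lem:good}
For every $\delta>0$ there is $\eta>0$ such that, for all $r\ge8$, the configuration on $\mathcal A(z,r)$ is $\eta$-good with probability at least $1-\delta$. For $r=8$ it is always $\eta$-good.
\end{lemma}

\begin{proof}
Write $\Lambda=\Lambda(z,2r)$, and let $\varepsilon=\varepsilon(\delta)>0$ be small. Suppose first that $r\le\varepsilon^{-3}$. Join the four clusters to their strips by disjoint lattice paths in $\mathcal A(z,2r)$, and let $W_i$ be the union of the $i$-th path and strip. All of $W_i$ has colour $i$ with probability at least $c(\varepsilon)$, so every configuration is $c(\varepsilon)$-good.

Now let $r>\varepsilon^{-3}$. Choose a set $Y$ of $O(\varepsilon^{-2})$ sites of $\partial\Lambda$ such that any two adjacent sites of $\partial\Lambda$ lie in $\Lambda(y,\varepsilon^2r)$ for some $y\in Y$. Consider the disjoint annuli
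\[
\mathcal B_y:=\Lambda(y,\varepsilon r)\setminus\Lambda(y,\varepsilon^2r),\qquad
\mathcal B'_y:=\Lambda(y,r/2)\setminus\Lambda(y,20\varepsilon r).
\]
Call $y$ \emph{bad} if each of them has an open and a closed crossing inside $\Lambda$, and one of them has a third monochromatic crossing disjoint from such a pair. The third crossing may leave $\Lambda$. Since $\Lambda$ lies in a half-plane with $y$ on its boundary, \ref{F1} and Reimer's inequality give $\P(y\text{ is bad})\lesssim\varepsilon^{2+c_0}$.

Let $H$ be the event that no $y\in Y$ is bad, and fix $\varepsilon$ so that $\P(H^c)\le\delta/2$. With probability at least $1-\delta$, the configuration $\xi$ on $\mathcal A(z,r)$ satisfies $\P(H\mid\xi)\ge1/2$. We show that every such $\xi$ is good.

Fix a quadruple, and let $K_i^*$ be the crossing cluster that follows $K_i$ in the cyclic order. The interface between them ends on $\partial\Lambda$, so both meet $\Lambda(y_i,\varepsilon^2r)$ for some $y_i\in Y$. Both therefore cross $\mathcal B_{y_i}$ and $\mathcal B'_{y_i}$.

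We claim that $\|y_i-y_j\|>10\varepsilon r$ for $i\ne j$. There are at least four crossing clusters, so one of $K_j,K_j^*$ differs from both $K_i$ and $K_i^*$. If the claim failed, that cluster would give a third crossing of $\mathcal B'_{y_i}$, and then $\P(H\mid\xi)=0$.

Next, fix a simple crossing $\sigma\subset K_i^*$ of $\mathcal B_{y_i}$. On $H$, no monochromatic crossing of $\mathcal B_{y_i}$ with the colour of $\sigma$ avoids $\sigma$. Apply duality in the annulus cut along $\sigma$. It gives a path of colour $i$ in $\mathcal B_{y_i}$ that meets every lattice path crossing $\mathcal B_{y_i}$ and avoiding $\sigma$. In particular it meets $K_i$. Thus $H$ implies the following event $\Phi_i$: every lattice path that crosses $\mathcal B_{y_i}$ outside $\Lambda$ contains a site joined to $K_i$ by a path of colour $i$ in $\mathcal B_{y_i}$. Given $\xi$, the event $\Phi_i$ has probability at least $1/2$, and it is monotone in the sites of $\mathcal B_{y_i}\setminus\Lambda$.

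The points $y_i$ are separated and in counterclockwise order. So there are four disjoint corridors in $\mathcal A(z,2r)$, of width $\asymp\varepsilon^2r$ and length $O(r)$, such that the $i$-th leads from $\Lambda(y_i,\varepsilon^2r)$ to $T_i(z,r)$ and avoids $\mathcal B_{y_j}$ for $j\neq i$. Let $W_i$ be the union of this corridor, $T_i(z,r)$ and $\mathcal B_{y_i}\setminus\Lambda$. By RSW, with probability at least $c(\varepsilon)$, a path of colour $i$ in $W_i$ runs from $\Lambda(y_i,\varepsilon^2r)$ to the outer end of $T_i(z,r)$. On $\Phi_i$ it is joined to $K_i$. By FKG, $\xi$ is $c(\varepsilon)/2$-good.
\end{proof}

We now connect two good annuli in series. It is important that the exponent $\kappa$ below does not depend on $\eta$.

\begin{lemma}\label{lem:series}
There is an absolute constant $\kappa>0$ with the following property. Let $z\in nU$, $L=\|z-z'\|\le\varepsilon_Un$ and $8\le r,r'\le L/100$. Condition on $\eta$-good configurations on $\mathcal A(z,r)$ and $\mathcal A(z',r')$, with quadruples $(K_i)$ and $(K_i')$. With probability
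\[
\gtrsim\eta^8\,(rr'/L^2)^\kappa\,(L/n)^{5/4},
\]
all the following paths exist in $[0,n]^2$, outside $\Lambda(z,r)\cup\Lambda(z',r')$:
\begin{itemize}
\item open paths from the left side to $K_3$, from $K_1$ to $K_3'$, and from $K_1'$ to the right side;
\item closed paths from each of $K_2,K_2'$ to the top, and from each of $K_4,K_4'$ to the bottom.
\end{itemize}
\end{lemma}

\begin{proof}
First require the eight events in the definition of goodness, each of probability at least $\eta$.

Next, prolong the $i$-th path from $z$ through the strips $T_i(z,2^jr)$, $j\ge1$, until $2^jr\in(L/100,L/50]$. Each $j$ takes a bounded number of crossings of colour $i$, in rectangles of bounded aspect ratio within these strips. The product of the probabilities of all these crossings is at least $(r/L)^\kappa$, by RSW. Do the same at $z'$.

Then choose corridors of width $\asymp L$ in the remaining part of $\Lambda(z,4L)$, as follows. One links strip $1$ of $z$ to strip $3$ of $z'$. Two others link strip $3$ of $z$ to $T_3(z,L)$, and strip $1$ of $z'$ to $T_1(z,L)$. For $i=2,4$, a branched corridor links both strips numbered $i$ to $T_i(z,L)$. These five corridors can be taken disjoint. This is clear when $z'=z+(L,0)$, and other positions are obtained by twisting that picture. A bounded number of further RSW crossings, in the corridors and strips, then connects any lengthwise crossings of the appropriate colour in the linked strips.

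The open crossings required so far define an increasing event $F^+$ of a set $V^+$ of sites, and the closed ones a decreasing event $F^-$ of a disjoint set $V^-$. Here $V^\pm\subset\Lambda(z,8L)$, and we include $T_i(z,L)$ in $V^+$ for odd $i$ and in $V^-$ for even $i$. By FKG,
\[
\P(F^+)\P(F^-)\gtrsim\eta^8(rr'/L^2)^\kappa.
\]
Finally require the event in \ref{F3}, and apply \ref{F4} with $V$ the set of sites of the square outside $\Lambda(z,8L)$.
\end{proof}

From now on we fix $\delta:=4^{-\kappa}/32$, and \emph{good} means $\eta$-good for the $\eta$ given by Lemma \ref{lem:good}.

\subsection{Upper bound of Theorem \ref{thm:main}}\label{sec:upper}

Let $X$ be either $\Sp$ or the set $\Pv^+$ of open pivotal sites, and define $h$ as in Theorem \ref{thm:key}. It suffices to treat these two cases. Indeed, the closed pivotal sites are handled like $\Pv^+$, after exchanging the colours and relabelling the sides of the square.

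Consider two configurations that differ only in $\Lambda\setminus\partial\Lambda$, for a box $\Lambda$ in the square. We say that $\Lambda$ \emph{distinguishes} them if some two sites of $\partial\Lambda$ are joined by an open path in $\Lambda$ in exactly one of them. If it does not, open paths can be rerouted inside $\Lambda$. In that case no larger box distinguishes them, and they give the same value of $f$.

\begin{lemma}\label{lem:switch}
Suppose that two configurations agree outside $\Lambda(z,r)$ and are distinguished by $\Lambda=\Lambda(z,2r)$. Then they can be labelled $\omega^+,\omega^-$ so that, for some quadruple of $\mathcal A(z,r)$, an open path of $\omega^+$ in $\Lambda$ joins $K_1$ to $K_3$, and a closed path of $\omega^-$ in $\Lambda$ joins $K_2$ to $K_4$.
\end{lemma}

\begin{proof}
Let $x_1,x_3\in\partial\Lambda$ be joined by an open path in $\omega^+$ but not in $\omega^-$. By duality, a closed path of $\omega^-$ joins two sites $x_2,x_4\in\partial\Lambda$, with $x_1,\dots,x_4$ in counterclockwise order. Let $K_i$ be the cluster of $x_i$ in the annulus. Then $K_1\ne K_3$ because of $\omega^-$, and $K_2\ne K_4$ because of $\omega^+$. Each of these pairs is joined within $\Lambda$ in one of the two configurations, so all four clusters are adjacent to $\Lambda(z,r)$.
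\end{proof}

For $A\subset\Lambda\setminus\partial\Lambda$, define an event $F(A,\Lambda)$ as follows.
\begin{itemize}
\item If $X=\Sp$, it is the event that $\Lambda$ distinguishes $\omega$ from $\omega^A$.
\item If $X=\Pv^+$, it is the event that, for some open $a\in A$, the box $\Lambda$ distinguishes $\omega$ from the configuration obtained by closing $a$.
\end{itemize}
This event depends only on $\omega,\omega'$ in $\Lambda$, and it shrinks as $\Lambda$ grows. For any partition $A=A_1\cup\dots\cup A_p$,
\begin{equation}\label{eq:sub}
\P(F(A,\Lambda))\le\sum_i\P(F(A_i,\Lambda)).
\end{equation}
For $\Pv^+$ this is a union bound. For $\Sp$, resample $A_1,\dots,A_p$ one after another. The configurations before and after step $i$ have the law of $(\omega,\omega^{A_i})$, and on $F(A,\Lambda)$ one of these pairs is distinguished.

A \emph{cell} of side $\ell\in\{1,4,16,\dots\}$ is a set $Q=z_Q+\{0,\dots,\ell-1\}^2$, where $z_Q$ is any site. If $\ell>1$, it splits into $16$ children of side $\ell/4$. Let $\Lambda_Q:=\Lambda(z_Q,16\ell)$, let $G_Q$ be the event that $\omega$ is good on $\mathcal A(z_Q,8\ell)$, and put
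\[
u(A,Q):=\P\big(F(A\cap Q,\Lambda_Q)\big),\qquad
v(A,Q):=\P\big(F(A\cap Q,\Lambda_Q)\cap G_Q\big).
\]
The event defining $u$ may be very rare, so conditioning on it could make $G_Q$ unlikely. The next lemma gets around this by passing to a smaller cell, with a gain that pays for the longer arms.

\begin{lemma}\label{lem:descend}
For every set $A$ and cell $Q$, there are $j\ge0$ and a descendant $Q'$ of $Q$ in generation $j$ such that
\[
v(A,Q')\ge\tfrac12\,4^{\kappa j}\,u(A,Q).
\]
\end{lemma}

\begin{proof}
Let $Q$ have side $\ell>1$. The event $F(A\cap Q,\Lambda_Q)$ implies $F(A\cap Q,\Lambda(z_Q,8\ell))$, which is independent of $G_Q$. Also, $\Lambda(z_Q,8\ell)$ contains $\Lambda_{Q'}$ for each child $Q'$. By Lemma \ref{lem:good} and \eqref{eq:sub},
\[
u(A,Q)\le v(A,Q)+\delta\sum_{Q'\text{ child of }Q}u(A,Q').
\]
For cells of side $1$ we have $u=v$. Let $v_j$ be the largest value of $v(A,\cdot)$ in generation $j$. Iterating,
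\[
u(A,Q)\le\sum_j(16\delta)^jv_j=\sum_j2^{-j}4^{-\kappa j}v_j\le2\max_j4^{-\kappa j}v_j.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:two}
Let $Q,\widetilde Q\subset nU$ be cells of side $\ell$ at distance between $10^4\ell$ and $10^6\ell$, with $\ell/n$ small enough in terms of $U$. For all $A\subset Q$ and $B\subset\widetilde Q$,
\begin{align}
h(A)&\lesssim u(A,Q)\,(\ell/n)^{5/4},\label{eq:one}\\
h(A,B)&\gtrsim u(A,Q)\,u(B,\widetilde Q)\,(\ell/n)^{5/4}.\label{eq:both}
\end{align}
\end{lemma}

\begin{proof}
If resampling $A$, or closing one of its sites, changes $f$, then $F(A,\Lambda_Q)$ occurs and $\Lambda_Q$ is pivotal. These two events are independent, and the second requires four alternating arms from $\Lambda_Q$ to the sides of the square. So \eqref{eq:one} follows from \eqref{eq:flip} and \ref{F2}.

For \eqref{eq:both}, take the descendants $Q',\widetilde Q'$ given by Lemma \ref{lem:descend}, in generations $j,j'$. Put $A'=A\cap Q'$ and $B'=B\cap\widetilde Q'$. Reveal $\omega$ and $\omega'$ in the disjoint boxes $\Lambda_{Q'}$ and $\Lambda_{\widetilde Q'}$. With probability $v(A,Q')v(B,\widetilde Q')$, both annuli are good and each box distinguishes a pair of configurations. Lemma \ref{lem:switch} then gives each box a quadruple and two states, $+$ and $-$, which we choose as functions of what has been revealed.

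Let $E$ be the event that this happens and that the paths of Lemma \ref{lem:series} exist for these quadruples. The inner radii of the annuli are $8\cdot4^{-j}\ell$ and $8\cdot4^{-j'}\ell$, and $L\asymp\ell$. Hence
\[
\P(E)\gtrsim v(A,Q')\,v(B,\widetilde Q')\,4^{-\kappa(j+j')}(\ell/n)^{5/4}
\gtrsim u(A,Q)\,u(B,\widetilde Q)\,(\ell/n)^{5/4}.
\]
On $E$, there is an open left-right crossing when both boxes are put in state $+$, and a closed top-bottom crossing in the other three cases. Since $h(A,B)\ge h(A',B')$, it remains to check that $h(A',B')\ge\P(E)$.

If $X=\Pv^+$, then $\omega$ itself is in state $+$ in both boxes, because closing a site creates no open path. So on $E$, both $A'$ and $B'$ contain an open pivotal site.

If $X=\Sp$, consider
\[
\Delta f:=f(\omega)-f(\omega^{A'})-f(\omega^{B'})+f(\omega^{A'\cup B'}).
\]
For $\chi_S(\omega)=\prod_{x\in S}\omega_x$ we have
\[
\Delta\chi_S=\chi_{S\setminus(A'\cup B')}(\omega)\big(\chi_{S\cap A'}(\omega)-\chi_{S\cap A'}(\omega')\big)\big(\chi_{S\cap B'}(\omega)-\chi_{S\cap B'}(\omega')\big).
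\]
These functions are orthogonal. Their squared norm is $4$ if $S$ meets both $A'$ and $B'$, and $0$ otherwise. Thus $\E[(\Delta f)^2]=4h(A',B')$. On $E$ we have $|\Delta f|=2$, which finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Only the upper bound is left. The function $h$ is subadditive and capacity is monotone. We may therefore split $nU$ into boundedly many pieces $D$, of diameter at most a small multiple of $n$, and treat each piece separately.

We apply Theorem \ref{thm:key} to $X\cap D$ with $\pi(r)=(r/n)^{5/4}$, so that $\Cap_\pi=n^{-5/4}\Cap_{5/4}$. The one-point bound was noted in Section \ref{sec:lower}. Let $A,B\subset D$ be as in \eqref{eq:two}, and choose a power $\ell$ of $4$ with
\[
10^5\ell\le\dist(A,B)<4\cdot10^5\ell.
\]
If $M$ is large, then $\ell\ge1$, and $A,B$ lie in two cells of side $\ell$. Lemma \ref{lem:two} applies to these cells, with a slightly larger $U$, and gives
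\[
h(A,B)\gtrsim h(A)h(B)(\ell/n)^{-5/4}.
\]
This is \eqref{eq:two}, after increasing $M$.
\end{proof}

We record a local form of the bound. For a cell $Q\subset nU$ of side $\ell$, with $\ell/n$ small, and for $A\subset Q$,
\begin{equation}\label{eq:local}
u(A,Q)\lesssim\ell^{-5/4}\Cap_{5/4}(A).
\end{equation}
To see this, enlarge $U$ slightly and take $B=\widetilde Q$ in Lemma \ref{lem:two}. Since $\Cap_{5/4}(\widetilde Q)\gtrsim\ell^{5/4}$, Section \ref{sec:lower} and \eqref{eq:one} give $u(\widetilde Q,\widetilde Q)\gtrsim1$. Then \eqref{eq:both} gives $u(A,Q)(\ell/n)^{5/4}\lesssim h(A)$, and Theorem \ref{thm:main} yields \eqref{eq:local}.

\section{Applications}

\subsection{Deterministic noise, proof of Corollary \ref{cor:noise}}\label{sec:noise}

We first recall why the spectral sample avoids the boundary. Let $U_m:=[1/m,1-1/m]^2$. For $n\ge m\ge3$,
\begin{equation}\label{eq:boundary}
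\P(\Sp_n\not\subset nU_m)\lesssim m^{-c_0}.
\end{equation}
Indeed, cover the remaining sites by squares of side $n/m$ along the boundary. Suppose that the $j$-th square from the nearest corner is pivotal. Then it has three alternating arms in a half-plane up to distance of order $jn/m$, and one arm continues from that scale to distance of order $n$. By \ref{F1} this has probability $\lesssim j^{-2}(j/m)^{c_0}$. Now use \eqref{eq:flip} and sum over the squares.

We also need the following results of Garban, Pete and Schramm \cite[Lemma 2.2 and Propositions 4.1, 5.2, 5.3]{GPS}, which we state with \ref{F2} inserted.

\begin{theorem}[\cite{GPS}]\label{thm:GPS}
Let $V\subset[0,n]^2$ be an axis-parallel square of side $r$, with $r$ larger than an absolute constant, and let $V'$ be the concentric square of side $r/3$. For a set of sites $W$ disjoint from $V$, put
\[
\lambda(V,W):=\E\big[\P(V\text{ is pivotal}\mid\omega_x,\ x\notin W)^2\big].
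\]
Then, for all sites $x,y\in V'$,
\begin{align*}
\P(\Sp\cap V\ne\emptyset,\ \Sp\cap W=\emptyset)&\le4\lambda(V,W),\\
\P(x\in\Sp,\ \Sp\cap W=\emptyset)&\gtrsim\lambda(V,W)\,r^{-5/4},\\
\P(x,y\in\Sp,\ \Sp\cap W=\emptyset)&\lesssim\lambda(V,W)\,r^{-5/4}(|x-y|\vee1)^{-5/4}.
\end{align*}
Moreover, the probability that $\Sp$ is nonempty and meets at most $k$ squares of the square grid of mesh $r$ is at most $C_k(r/n)^{1/2}$.
\end{theorem}

Apply the second moment method to $\mu(\Sp)\mathbf 1_{\{\Sp\cap W=\emptyset\}}$, as in Section \ref{sec:lower}. For every $A\subset V'$ we get
\begin{equation}\label{eq:cond}
\P(\Sp\cap A\ne\emptyset,\ \Sp\cap W=\emptyset)\gtrsim\lambda(V,W)\,r^{-5/4}\Cap_{5/4}(A).
\end{equation}

\begin{proof}[Proof of Corollary \ref{cor:noise}]
Part (a) follows from \eqref{eq:flip}, Theorem \ref{thm:main} and \eqref{eq:boundary}. For part (b), let $\gamma_n$ denote the covariance, which is given by \eqref{eq:cov}.

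\emph{Necessity.} Assume that $\gamma_n\to0$, and fix $U$. By monotonicity of capacity, it suffices to prove \eqref{eq:dense} when $s$ is small in terms of $U$. Put $V=nJ$, and let $W$ consist of all sites outside $V$. By \ref{F3},
\[
\lambda(V,W)=\P(V\text{ is pivotal})^2\gtrsim s^{5/2}.
\]
So \eqref{eq:cond}, applied to the set of all sites of $V'$, gives $\P(\emptyset\ne\Sp\subset V)\gtrsim s^{5/2}$ for large $n$.

Let $A=A_n\cap V$, and take a cell $Q$ of side $\asymp sn$ that contains the sites of $V$. Let $\phi$ be the conditional expectation of $f$ given the sites of $\Lambda_Q$. Its Fourier coefficients are $\widehat f(S)\mathbf 1_{\{S\subset\Lambda_Q\}}$, and
\[
|\phi(\omega)-\phi(\omega^A)|\le2\,\P(\Lambda_Q\text{ is pivotal})\,\mathbf 1_{F(A,\Lambda_Q)}.
\]
By \ref{F2} and \eqref{eq:local},
\[
\P(\Sp\subset\Lambda_Q,\ \Sp\cap A\ne\emptyset)=\tfrac12\E\big[(\phi(\omega)-\phi(\omega^A))^2\big]\lesssim s^{5/2}(sn)^{-5/4}\Cap_{5/4}(A).
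\]
A subset of $V$ either meets $A$ or avoids $A_n$. Therefore
\[
s^{5/2}\lesssim\gamma_n+s^{5/2}(sn)^{-5/4}\Cap_{5/4}(A_n\cap nJ),
\]
with a constant depending only on $U$. Letting $n\to\infty$ gives \eqref{eq:dense}.

\emph{Sufficiency.} Fix $m\ge3$, and let $1/s$ be a multiple of $m$. Tile $nU_m$ by grid squares $V_j$ of side $sn$, and let $Z$ be the number of them that meet $\Sp$. The events
\[
E_j:=\{\Sp\cap A_n\cap V_j'\ne\emptyset,\ \Sp\cap(A_n\setminus V_j)=\emptyset\}
\]
are disjoint. By \eqref{eq:dense}, \eqref{eq:cond} and the first bound of Theorem \ref{thm:GPS}, there is $a>0$, depending on $m$ but not on $s$, such that for large $n$ and all $j$,
\[
\P(E_j)\ge a\,\P(\Sp\cap V_j\ne\emptyset,\ \Sp\cap A_n=\emptyset).
\]
Summing over $j$ gives $\E[Z\mathbf 1_{\{\Sp\cap A_n=\emptyset\}}]\le1/a$. Separating the cases $\Sp\not\subset nU_m$, $Z\le k$ and $Z>k$, we obtain
\[
\limsup_{n\to\infty}\gamma_n\le Cm^{-c_0}+C_ks^{1/2}+\frac1{ak}.
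\]
Let $s\to0$, then $k\to\infty$, and then $m\to\infty$.
\end{proof}

\subsection{Gluing along a compact set, proof of Corollary \ref{cor:glue}}

\begin{proof}[Proof of Corollary \ref{cor:glue}]
Let $K_s$ be the closed $s$-neighbourhood of $K$, and let $A_{n,s}$ be the set of sites in $nK_s$. By Parseval's identity,
\[
\E\big[\mathrm{Var}(f_n\mid\mathcal F_{n,s})\big]=\P(\Sp_n\cap A_{n,s}\ne\emptyset).
\]
Write $\mathcal C$ for Riesz capacity of order $5/4$, the reciprocal of the minimal energy.

Suppose that $\mathcal C(K)=0$. Spreading the mass of each site uniformly over its hexagon shows that $n^{-5/4}\Cap_{5/4}(A_{n,s})\lesssim\mathcal C(K_{2s})$ for large $n$. By Theorem \ref{thm:main} and \eqref{eq:boundary},
\[
\limsup_{n\to\infty}\P(\Sp_n\cap A_{n,s}\ne\emptyset)\le Cm^{-c_0}+C_m\mathcal C(K_{2s}).
\]
By weak compactness and lower semicontinuity of energy, $\mathcal C(K_{2s})\to\mathcal C(K)=0$ as $s\to0$. It remains to let $m\to\infty$.

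Conversely, let $\nu$ be a probability measure on $K$ of finite energy. It gives no mass to line segments, since $5/4>1$. After restricting and normalizing, we may thus assume that it is carried by some $U_m$. Let $\mu_n$ be its image under the map that sends $x$ to a site nearest to $nx$. For large $n$, the measure $\mu_n$ lives on $A_{n,s}\cap nU_{m+1}$. Its energy in \eqref{eq:cap} is at most $Cn^{-5/4}$ times the energy of $\nu$. Theorem \ref{thm:main} then bounds the hitting probability below by a positive constant independent of $s$.
\end{proof}

\subsection{Critical clusters, proof of Corollary \ref{cor:cluster}}\label{sec:cluster}

\begin{proof}[Proof of Corollary \ref{cor:cluster}]
Let $X$ be the open cluster of $0$, let $n=|x|$, and put $\pi(r):=\alpha_1(n)^2/\alpha_1(r)$. By RSW and quasi-multiplicativity, $\pi$ satisfies \eqref{eq:pi}. The same tools give, for $y,z$ within distance $n/2$ of $x$ and $0\le r\le n/10$,
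\[
\P(0\leftrightarrow\Lambda(z,r))\asymp\pi(r\vee1),\qquad
\P(y,z\in X)\lesssim\frac{\pi(1)^2}{\pi(|y-z|\vee1)}.
\]
The lower bound follows as in Section \ref{sec:lower}.

For the upper bound, split $x+A$ into boundedly many pieces $D$ of diameter at most $n/1000$. Two sets $B_1,B_2\subset D$ as in \eqref{eq:two} lie in a box $\Lambda(z,r)$, with $z\in D$, $r\le n/100$ and $r\asymp\dist(B_1,B_2)$. Put $p_i:=\P(B_i\leftrightarrow\partial\Lambda(z,2r))$. By independence,
\[
h(B_i)\le p_i\,\P(0\leftrightarrow\Lambda(z,2r+1))\lesssim p_i\,\pi(r).
\]
Both sets meet $X$ if both are connected to $\partial\Lambda(z,2r)$, the annulus $\mathcal A(z,r)$ contains an open circuit around $\Lambda(z,r)$, and $0\leftrightarrow\Lambda(z,r)$. By FKG and RSW,
\[
h(B_1,B_2)\gtrsim p_1p_2\,\pi(r)\gtrsim h(B_1)h(B_2)/\pi(r).
\]
So Theorem \ref{thm:key} applies, and $\Cap_\pi=\alpha_1(n)^2\Cap_{1/\alpha_1}$.
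\end{proof}

\subsection{Remark on the scope of Theorem \ref{thm:main}}\label{sec:remark}

The constants in Theorem \ref{thm:main} are not uniform up to the boundary of the square, where half-plane exponents change the kernel. The theorem also gives no upper bound on the probability that $A$ is pivotal as a whole, that is, that an adversary controlling $A$ can decide the crossing. That quantity need not be subadditive in $A$, and subadditivity is what makes \eqref{eq:tele} nonnegative.

\end{document}
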